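\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title[Non-existence of averages for Navier--Stokes flows]
{Non-existence of averages for Navier--Stokes flows with a steady force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the three-dimensional Navier--Stokes equations with a time-independent force can have an open set of global smooth solutions without time averages. The domain is a long periodic box and the force is a trigonometric polynomial. Along each of these solutions the mean velocity fails to converge, and the pointwise emergence of Kiriki, Nakano and Soma grows at least stretched exponentially. The proof places a coded wandering domain in the phase space of the fluid. To this end we show that every smooth family of vector fields in dimension at most four is, up to an arbitrarily small error, the Navier--Stokes dynamics on an attracting manifold. In particular steady forces can produce strange attractors, as Ruelle and Takens proposed.
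\end{abstract}

\maketitle

\section{Introduction}

The statistical theory of turbulence assumes that a fluid driven by a steady force has \emph{long-time averages}. The mean velocity, for instance, is defined as such an average. This assumption has not been derived from the Navier--Stokes equations, and the mathematical theory replaces the limit by a generalized limit \cite[Chapter IV]{FMRT}. Foias, Rosa and Temam \cite{FRT} proved that true limits exist almost everywhere with respect to stationary statistical solutions. That leaves open whether they exist for typical initial data, or even for a dense set of them. A related problem goes back to Ruelle and Takens \cite{RT}: to prove that the equations with a steady force can have a \emph{strange attractor}.

For diffeomorphisms, the question whether many orbits can lack averages was put by Ruelle \cite{Ru} and Takens \cite{Ta}. Building on \cite{CV,KS}, Kiriki, Nakano and Soma \cite{KNS} showed that near a homoclinic tangency a whole open set can be made to follow a prescribed symbolic code. By choosing the code well, they made its averages oscillate over an infinite-dimensional set of measures. In this paper we carry that idea over to the Navier--Stokes equations. We find that averages can fail to exist on an open set (Theorem \ref{thm:main}), and that strange attractors do occur (Corollary \ref{cor:RT}).

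\subsection{Averages and emergence}

Let $\T=\R/2\pi\Z$, and let $\T_L=\T^2\times(\R/2\pi L\Z)$ for an integer $L\ge1$. We consider
\begin{equation}\label{eq:NS}
\partial_tu+(u\cdot\nabla)u+\nabla\varpi=\Delta u+F(x),\qquad \operatorname{div}u=0\qquad\text{on }\T_L .
\end{equation}
Velocities and forces are always real, divergence free and of mean zero. Any other positive viscosity reduces to this one by scaling $u$, $t$ and $F$.

Let $u$ be a global solution whose orbit is precompact in $L^2$. Its empirical measures are $\frac1T\int_0^T\delta_{u(t)}\,dt$. Let $\mathcal A(u)$ be the set of their accumulation points as $T\to\infty$, with the first Wasserstein distance $W_1$ induced by the $L^2$ norm. All continuous observables have averages along $u$ exactly when $\mathcal A(u)$ is one point. Write $\mathcal N(\delta,S)$ for the least number of closed balls of radius $\delta$ that cover $S$. The following is the continuous-time form of the notion introduced in \cite{KNS}, after Berger \cite{Be}.

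\begin{dfn}
The \emph{pointwise emergence} of $u$ at scale $\delta$ is $\mathscr E_u(\delta)=\mathcal N(\delta,\mathcal A(u))$.
\end{dfn}

\subsection{Complicated dynamics in fluid equations}

The closest earlier result known to us is due to Vakulenko \cite{Va}. He obtained strange attractors for the Oberbeck--Boussinesq system, where the fluid is coupled to a temperature field with adjustable sources. His proof, like ours, belongs to the method of realizing vector fields on center manifolds, which Pol\'a\v cik developed for parabolic equations (see \cite{DP}). Lu, Wang and Young \cite{LWY} found strange attractors for parabolic equations that are kicked periodically in time.

For the Euler equations, Tao \cite{Tao} and Torres de Lizaur \cite{TdL} embedded finite-dimensional dynamics by choosing a Riemannian manifold of high dimension. Their invariant sets are not asserted to attract. The universality theorem of \cite{BFP} concerns the paths of particles in a stationary flow, rather than the evolution of the velocity. For \eqref{eq:NS} itself, periodic solutions have been obtained by bifurcation theory and with computer assistance \cite{BBLV}. We know of no earlier proof of a strange attractor, or of an open set of solutions without averages.

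\subsection{Main result}

\begin{mainthm}\label{thm:main}
For every sufficiently large integer $L$ there are a trigonometric polynomial force $F$ on $\T_L$, a non-empty $H^2$-open set $\mathcal U$ of initial velocities and a number $\alpha>0$ with the following properties. For every $u(0)\in\mathcal U$:
\begin{enumerate}
\item the solution of \eqref{eq:NS} is global, smooth for $t>0$, and precompact in $L^2$;
\item the mean velocity $\frac1T\int_0^Tu(t)\,dt$ has no limit as $T\to\infty$, even weakly in $L^2$;
\item $\mathscr E_u(\delta)\ge\exp(\delta^{-\alpha})$ for all small $\delta>0$.
\end{enumerate}
\end{mainthm}

So the generalized limits of \cite{FMRT} cannot be replaced by ordinary ones, even for a dense set of initial data. The main new ingredient is a realization theorem, Theorem \ref{thm:real}. It also gives the following.

\begin{cor}\label{cor:RT}
Let $L$ be a sufficiently large integer.
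\begin{enumerate}
\item For a non-empty open set of smooth forces, \eqref{eq:NS} has an asymptotically stable invariant set on which the flow is orbit equivalent to a suspended Plykin attractor. The same holds with a geometric Lorenz attractor.
\item For some trigonometric polynomial force, \eqref{eq:NS} has infinitely many asymptotically stable periodic orbits.
\end{enumerate}
\end{cor}

\begin{rmk}
The proof uses the third dimension and the length of the box. It does not cover the cube or planar flows. The forces in Theorem \ref{thm:main} are special, and we do not claim that they form an open set.
\end{rmk}

\begin{rmk}
Two further ideas are borrowed. That small-scale forcing acts on a large-scale flow through a velocity-dependent Reynolds stress is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. We show that this stress can be prescribed almost at will. Also, the perturbations in \cite{KNS} have infinitely many disjoint supports in phase space, which we cannot arrange by changing a force. We therefore steer the code with finitely many parameters, as Berger and Biebler did in \cite{BB}. Theorems \ref{thm:code} and \ref{thm:adapted} below are variants of results in \cite{KNS,BB}, proved here for a model that makes the arguments short.
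\end{rmk}

\section{Key definitions and outline of proof}

\subsection{Preliminary definitions}

Put $\eps=1/L$ and $z=\eps x_3\in\T$. We write $u_h=(u_1,u_2)$, and $\langle\cdot\rangle$ for the average over $(x_1,x_2)$. For a velocity $u$ the field $\langle u\rangle$ is horizontal, and we view it as a map $\T\to\R^2$.

The symbol $\|\cdot\|$ applied to a function denotes the Wiener norm, the sum of the moduli of the Fourier coefficients of all components. It is an algebra norm. Let $\A$ be the space of maps $V:\T\to\R^2$ with $\|V\|<\infty$. Let $\mathcal V$ be the space of those with mean zero and
\[
\|V\|_{1/2}=\sum_n(1+|n|)^{1/2}\bigl(|\widehat V_1(n)|+|\widehat V_2(n)|\bigr)<\infty .
\]
Let $\mathcal W$ be the space of velocities $W$ on $\T_L$ with $\langle W\rangle=0$ and $\|W\|<\infty$. Every frequency occurring in $\mathcal W$ has length at least $1$. Our phase space is $\mathcal X=\mathcal V\oplus\mathcal W$. The $H^2$ velocities embed in it continuously and densely. Solutions that are bounded in $\mathcal X$ are bounded in $L^\infty$, so they are unique and smooth for $t>0$.

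\subsection{Attracting realizations}

\begin{dfn}
Let $Y$ be a $C^1$ vector field on a closed ball $B\subset\R^n$. A force $F$ \emph{realizes} $Y$ if there are a $C^1$ map $\iota:B\to\mathcal X$, a continuous affine map $\Xi:L^2\to\R^n$ with $\Xi\circ\iota=\mathrm{id}$, and constants $\tau,C,\beta>0$ such that the following hold.
\begin{itemize}
\item[(R1)] If $\xi(t)$ is an orbit segment of $Y$ in $B$, then $\iota(\xi(\tau t))$ solves \eqref{eq:NS}.
\item[(R2)] Let $\mathcal O\subset B$ be an open set whose forward orbit stays in a compact subset of $\operatorname{int}B$. Then $\iota(\mathcal O)$ has an open neighborhood $\mathcal U$ in $\mathcal X$ such that each solution with $u(0)\in\mathcal U$ is global and satisfies
\[
\|u(t)-\iota(\xi(\tau t))\|_{\mathcal X}\le Ce^{-\beta t}\operatorname{dist}(u(0),\iota(B))\qquad(t\ge0)
\]
for some orbit with $\xi(0)\in\mathcal O$.
\end{itemize}
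\end{dfn}

\begin{thm}\label{thm:real}
Let $n\le4$, $r\ge1$ and $\delta>0$. Let $X=(X_p)_{p\in\R^d}$ be a smooth family of vector fields on $\R^n$, let $B\subset\R^n$ be a closed ball, and let $P\subset\R^d$ be a closed cube. For every sufficiently large integer $L$ there are trigonometric polynomial forces $F_p$ on $\T_L$ and a family $Y=(Y_p)$ with $\|Y-X\|_{C^r(B\times P)}<\delta$, such that $F_p$ realizes $Y_p$ for each $p\in P$.

Moreover, every smooth force close enough to $F_p$ realizes a vector field that is $\delta$-close to $X_p$ in $C^r(B)$.
\end{thm}

\subsection{Coding on a wandering domain}\label{ss:model}

We fix a model family. Here and in Sections \ref{s:code} and \ref{s:adapted}, $(x,y)$ are coordinates in a plane. Let
\[
\theta=10^{-3},\quad\lambda=2+10^{-4},\quad\gamma=1-2/\lambda,\quad J=[-3,3],\quad P=[-\tfrac12,\tfrac12]^{12}.
\]
Choose twelve disjoint closed intervals $G_i\subset(-\gamma/5,\gamma/5)$ with centers $g_i$, indexed by $i\in\Z/12\Z$. Choose smooth functions $\varphi_p$, supported in $(-\gamma/5,\gamma/5)$ and affine in $p$, with $\varphi_p(x)=p_i+(x-g_i)^2$ on $G_i$. Define
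\[
f_p(x,y)=\begin{cases}
(\lambda x\mp(\lambda-1),\ \theta y\pm(1-\theta))&\text{on }D_\pm=\pm[\gamma/4,2]\times J,\\
(y+1+\varphi_p(x),\ -x)&\text{on }D_0=[-\gamma/5,\gamma/5]\times J.
\end{cases}
\]
The outer branches form a horseshoe. The middle one has twelve folds, which the parameters move independently.

The three branches preserve orientation and have disjoint images. So $f_0$ extends to a diffeomorphism of $\R^2$ that is isotopic to the identity. The map $f_p$ is $f_0$ followed by the shear $(x,y)\mapsto(x+(\varphi_p-\varphi_0)(-y),y)$. Running first an isotopy to $f_0$ and then the linear isotopy to the shear gives a smooth family of vector fields on $\R^2\times\T$ with return maps $f_p$. The closed orbits through the fixed points $\pm(1,1)$ do not depend on $p$. Embed $\R^2\times\T$ in $\R^3$ so that these two orbits have different time-averaged positions. Cut off the fields away from the compact set swept out by $D_0\cup D_+\cup D_-$ in one turn, for $p\in P$. This gives the \emph{model family} $X$ on $\R^3$. Let $B$ be a ball containing its support in the interior.

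A \emph{word} is a string of the letters $+$ and $-$. An orbit of a vector field close to $X_p$ has an \emph{itinerary}, which records whether its successive visits to the section lie in $D_+$, $D_-$ or $D_0$.

\begin{dfn}
A non-empty open set $\mathcal O\subset B$ is \emph{coded} by the words $(w_j)_{j\ge1}$ if its forward orbit stays in a compact subset of $\operatorname{int}B$ and all its points have the itinerary $0\,c_1\,0\,c_2\,0\cdots$, where $c_j$ is a word whose middle third is $w_j$.
\end{dfn}

\begin{thm}\label{thm:code}
Let $Y$ be sufficiently close to the model family in $C^4(B\times P)$, let $m$ be sufficiently large, and put $m_j=\lfloor(4/3)^jm\rfloor$. For any words $w_j$ of lengths $m_j$, there is $p\in P$ such that $Y_p$ has an open set coded by $(w_j)$.
\end{thm}

\subsection{Adapted code}

For a bounded orbit $\xi(t)$ in $\R^3$, define $\mathcal A(\xi)$ in the same way as $\mathcal A(u)$.

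\begin{thm}\label{thm:adapted}
There are words $w_j$ of lengths $m_j$ with the following property. Let $Y$ be sufficiently close to the model family, and let $\xi(t)$ be an orbit of $Y_p$ that starts in a set coded by $(w_j)$. Then $\frac1T\int_0^T\xi(t)\,dt$ does not converge. Moreover $\mathcal N(\delta,\mathcal A(\xi))\ge\exp(\delta^{-\alpha})$ for all small $\delta$, where $\alpha>0$ does not depend on the orbit.
\end{thm}

\subsection{Plan of the proof}

Apply Theorem \ref{thm:real} to the model family, with $r=4$ and $\delta$ small. Take the words of Theorem \ref{thm:adapted}, and then the parameter $p$ and the set $\mathcal O$ of Theorem \ref{thm:code}. Put $F=F_p$. Property (R2) gives an open subset of $\mathcal X$, whose trace on $H^2$ is open and non-empty. A solution starting there is asymptotic to $\iota(\xi(\tau t))$ for a coded orbit $\xi$, which proves (1). The map $\Xi$ is affine and continuous, and $\Xi(u(t))-\xi(\tau t)\to0$. This proves (2). It also shows that the Lipschitz map $\Xi_*$ sends $\mathcal A(u)$ onto $\mathcal A(\xi)$, which proves (3) with a smaller $\alpha$. Thus Theorem \ref{thm:main} follows.

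For Corollary \ref{cor:RT}(1), let $X$ be a vector field on $\R^3$ with a suspended Plykin attractor \cite{Pl} or a geometric Lorenz attractor \cite{GW}. Both persist under small smooth perturbations. Apply Theorem \ref{thm:real}, and use (R2) on a trapping region. For (2), we use Robinson's theorem \cite{Ro}: a $C^3$ one-parameter family of surface diffeomorphisms that nondegenerately unfolds a quadratic homoclinic tangency of a dissipative saddle contains maps with infinitely many sinks. The hypothesis is open among families, so it suffices to apply Theorem \ref{thm:real} to the suspension of such a family.

Theorems \ref{thm:real}, \ref{thm:code} and \ref{thm:adapted} are proved in Sections \ref{s:real}, \ref{s:code} and \ref{s:adapted}.

\section{Preliminary}

We recall two classical results. The first is the center manifold theorem with asymptotic phase; see \cite[\S6.1]{He} and \cite{HPS,CHT}.

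\begin{lem}\label{lem:cm}
Given $k,r\ge1$ and $C_0,\beta_0>0$, there are $\eta_0,C,\beta>0$ with the following property. Let $\mathcal Y,\mathcal Z$ be Banach spaces, $E(t)$ a strongly continuous semigroup on $\mathcal Y$, and $\Gamma(t):\mathcal Z\to\mathcal Y$, $t>0$, bounded operators with
\[
\Gamma(t+s)=E(t)\Gamma(s),\qquad\|E(t)\|\le C_0e^{-\beta_0t},\qquad\int_0^1\|\Gamma(t)\|\,dt\le C_0 .
\]
Let $(f,g):\R^k\times\{\|y\|<1\}\to\R^k\times\mathcal Z$ have $C^{r+1}$ norm $\eta\le\eta_0$. Then the system
\[
\dot\xi=f(\xi,y),\qquad y(t)=E(t)y(0)+\int_0^t\Gamma(t-s)\,g(\xi(s),y(s))\,ds
\]
has an invariant graph $y=h(\xi)$ with $\|h\|_{C^r}\le C\eta$. Every solution with $\|y(0)-h(\xi(0))\|\le\eta_0$ is global, and its distance from some solution on the graph is at most $Ce^{-\beta t}\|y(0)-h(\xi(0))\|$ for all $t\ge0$.
\end{lem}

It matters below that the constants do not depend on the spaces. To see this, fix $T$ with $C_0e^{-\beta_0T}\le1/4$. On $\{\|y\|<1/(2C_0)\}$ the time-$T$ map is $O(\eta)$-close in $C^{r+1}$ to $(\xi,y)\mapsto(\xi,E(T)y)$, by the contraction principle. The graph transform uses only this bound and $\|E(T)\|\le1/4$.

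The second result is Newhouse's persistence of tangencies \cite[\S\S4.2, 4.3, 6.1]{PT}.

\begin{lem}\label{lem:newhouse}
Suppose that the stable and unstable foliations of a horseshoe of a $C^2$ surface diffeomorphism have a curve of quadratic tangencies. Suppose that the stable and unstable laminations cut this curve in Cantor sets whose thicknesses have product greater than $1$, and whose convex hulls each contain an endpoint of the other in the interior. Then the two Cantor sets intersect, and so do their continuations for every $C^2$-close diffeomorphism.
\end{lem}

\section{Proof of Theorem \ref{thm:real}}\label{s:real}

The horizontal average of the velocity obeys a system of two viscous conservation laws on the circle. We first choose a flux for which that system has the desired dynamics. We then produce this flux as a Reynolds stress.

\subsection{An operator with a four-dimensional kernel}

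Call a smooth map $U:\T\to GL_2(\R)$ \emph{balanced} if it is even and $\int_\T U=\int_\T U^{-1}=0$. In that case
\[
G(z)=\int_0^zU^{-1},\qquad H(z)=\int_0^zU
\]
are odd and periodic. On maps $v:\T\to\R^2$ of mean zero we consider
\[
\cL v=\bigl(U(U^{-1}v)'\bigr)'=v''+(Av)',\qquad A=-U'U^{-1}.
\]
For $\xi=(\xi_1,\xi_2)\in\R^2\times\R^2$, the function $v_\xi=U(\xi_1+G\xi_2)$ satisfies $\cL v_\xi=0$. It has mean zero because $UG$ is odd.

Identify $\R^2$ with $\mathbb C$. Let $a_0$ be the first positive zero of the Bessel function $J_0$. Then $U_0(z)=e^{ia_0\cos z}$ is balanced. The alternating series for $J_0$ gives
\[
J_0(\sqrt6)\le1-\tfrac32+\tfrac9{16}-\tfrac3{32}+\tfrac9{1024}<0,\qquad\text{so}\quad a_0^2<6 .
\]

\begin{lem}\label{lem:spec}
Let $U$ be balanced and $C^2$-close to $U_0$. Then $0$ is a semisimple eigenvalue of $\cL$ with eigenspace $\{v_\xi\}$, and all other eigenvalues have negative real part.
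\end{lem}

\begin{proof}
First let $U=U_0$, and view $\cL$ as a complex linear operator on all of $L^2(\T,\mathbb C)$. The substitution $v=e^{(ia_0/2)\cos z}\phi$ conjugates it to
\[
\widetilde\cL\phi=\phi''+\bigl(\tfrac14a_0^2\sin^2z+\tfrac i2a_0\cos z\bigr)\phi .
\]
Let $\phi_1,\dots,\phi_4$ be an orthonormal basis of a four-dimensional invariant subspace. The four lowest eigenvalues of $-\partial_z^2$ are $0,1,1,4$. Hence the trace of $\widetilde\cL$ on this subspace has real part at most
\[
-\sum_j\|\phi_j'\|_{L^2}^2+a_0^2\le-6+a_0^2<0 .
\]
So at most three eigenvalues, counted with algebraic multiplicity, lie in the closed right half-plane. The functions of mean zero form an invariant hyperplane, and the quotient accounts for one eigenvalue $0$. The $v_\xi$ form a space of complex dimension two and account for the other two. This proves the lemma for $U_0$.

The operators $\cL$ are uniformly sectorial with compact resolvent, and their resolvents depend continuously on $U$. So for some $\beta_0>0$ and all $U$ near $U_0$, the spectral subspace for $\{\operatorname{Re}>-\beta_0\}$ has real dimension four. If $U$ is balanced, the $v_\xi$ fill it.
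\end{proof}

For such a $U$, write the spectral projection onto the kernel as $\Pi v=v_{\Xi_0(v)}$. For periodic $q$ put
\[
\ell(q')=\Bigl(\int_\T U^{-1}q,\ \int_\T HU^{-1}q\Bigr)\in\R^4 .
\]
This is well defined, since $\int U^{-1}=\int HU^{-1}=0$. Taking $q=U(U^{-1}v)'$ and integrating by parts gives $\ell(\cL v)=(0,-\int v)=0$. The four components of $\ell$ are independent, because $H'=U$ is invertible. The range of $\cL$ is $\ker\Pi$, so
\begin{equation}\label{eq:Xi}
\Xi_0=\Lambda\circ\ell\qquad\text{for some }\Lambda\in GL_4(\R).
\end{equation}

\begin{lem}\label{lem:span}
For every $D\ge1$ there is a map $U$ as in Lemma \ref{lem:spec} such that every polynomial vector field of degree at most $D$ on $\R^4$ has the form
\[
\xi\mapsto\Xi_0\bigl(\partial_z[N(z,v_\xi(z))]\bigr),
\]
where $N(z,v)\in\R^2$ is a polynomial in $v$ with smooth coefficients.
\end{lem}

\begin{proof}
Let $\mathcal P$ be the space of these vector fields. Write $N(z,v)=U\rho(z,U^{-1}v)$. By \eqref{eq:Xi}, we need the fields
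\[
\int_\T\bigl(\rho(z,\xi_1+G\xi_2),\ H\rho(z,\xi_1+G\xi_2)\bigr)\,dz,\qquad\deg\rho\le D,
\]
to fill $\mathcal P$. For constant matrices $G,H$, let $\mathcal P(G,H)$ be the space of the integrands, with $\rho$ independent of $z$. The integrals form a subspace of $\mathcal P$. It is closed, so it contains $\mathcal P(G(z),H(z))$ for each $z$.

The spaces $\mathcal P(G,H)$, over all pairs of matrices, span $\mathcal P$. Indeed, varying $H$ separates the two components. Varying $G$ and $\rho$ gives all powers, up to the $D$-th, of every linear form with non-zero $\xi_1$-part. So for some $k$, the $k$-tuples of pairs whose spaces span $\mathcal P$ form a non-empty Zariski open set, which is dense. Fix $0<z_1<\dots<z_k<\pi$. It remains to find a balanced $U$ near $U_0$ for which $(G(z_j),H(z_j))_j$ lies in this set.

Start from $U_1=\exp(ia\cos z+b\cos3z)$, with $b\ne0$ real and small. Since $a_0$ is a simple zero of $J_0$, there is a complex $a$ near $a_0$ with $\int U_1=0$. As $U_1(z+\pi)=U_1(z)^{-1}$, the map $U_1$ is balanced. Also $|U_1|$ is constant on no interval.

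A variation $\dot U$ of $U_1$, supported in an interval, changes the increment of $(G,H)$ over that interval by
\[
\Bigl(-\int U_1^{-1}\dot UU_1^{-1},\ \int\dot U\Bigr)
\]
to first order. This linear map is onto. Otherwise $U_1QU_1$ would be constant on the interval for some real matrix $Q\neq0$. Writing $Q\zeta=Q_1\zeta+Q_2\bar\zeta$, we have $U_1QU_1\zeta=U_1^2Q_1\zeta+|U_1|^2Q_2\bar\zeta$, and constancy forces $Q_1=Q_2=0$.

Apply this to the $k+1$ intervals into which the $z_j$ cut $(0,\pi)$, and extend the variations evenly. By the submersion theorem, small smooth changes of $U_1$ move $(G(z_j),H(z_j))_j$ over an open set while keeping $G(\pi)=H(\pi)=0$. The last condition says that $U$ stays balanced.
\end{proof}

\subsection{Prescribing the Reynolds stress}

Let $e(z)=(\cos z,\sin z)$ and $0<c\le1/10$. A \emph{wave system} consists of finitely many vectors $K=(k,\pm1)$, with distinct $k\in\Z_{>0}^2$, and of amplitudes $a_K(z,p)\in\R^3$ orthogonal to $K$. The amplitudes are trigonometric polynomials in $z$ and smooth in $p$. For $V\in\A$ with $\|V\|\le3c$, put
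\begin{equation}\label{eq:Z}
Z(V)=\operatorname{Re}\sum_K\frac{a_Ke^{iK\cdot x}}{|K|^2+ik\cdot V},\qquad
R(V)=\langle Z_3Z_h\rangle=\frac12\sum_K\frac{(a_K)_3(a_K)_h}{|K|^4+(k\cdot V)^2}.
\end{equation}
Here $Z(V)$ is the response to the force $\operatorname{Re}\sum a_Ke^{iK\cdot x}$ in a uniform stream $V$, and $R(V)$ is its Reynolds stress. The cross terms in $\langle Z_3Z_h\rangle$ vanish because the $\pm k$ are distinct. Since $\|k\cdot V\|\le|K|^2/2$, both maps extend holomorphically to complex $V$ with $\|V\|\le3c$.

\begin{lem}\label{lem:stress}
Let $R^\sharp(z,V,p)\in\R^2$ be a polynomial in $V$ with coefficients smooth in $(z,p)$, and let $P'$ be a closed cube. There are wave systems for which $R$ is arbitrarily $C^{r+1}$-close to $R^\sharp$, as a map $\{\|V-ce\|\le c/20\}\times P'\to\A$.
\end{lem}

\begin{proof}
We approximate uniformly on the complex ball $\|V-ce\|\le c/10$, and the Cauchy estimates then control the derivatives in $V$. The factors that we approximate do not involve $p$, so the derivatives in $p$ are controlled too.

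On this ball $s=e\cdot V/c$ satisfies $\|s-1\|\le1/10$. So $s\,(1+(s^2-1))^{-1/2}=1$, and truncating the binomial series gives odd polynomials in $V$ that converge to $1$. Multiplying the odd part of $R^\sharp$ by them, we may assume that $R^\sharp$ is even in $V$. Powers of the forms $\omega\cdot V$, $\omega\in\Z_{>0}^2$, span the homogeneous polynomials of each degree. Every coefficient is a difference of two positive functions. Hence $R^\sharp$ is a finite sum of terms
\[
\rho(z,p)\,(\omega\cdot V)^{2j}\,b,\qquad\rho>0,\quad b\in\{\pm(1,0),\pm(0,1)\}.
\]

Put $t=(\omega\cdot V)^2$. For $k=n\omega$, the function $(|K|^4+(k\cdot V)^2)^{-1}$ is a constant multiple of $(1+\tau_nt)^{-1}$, where $\tau_n=n^2/(n^2|\omega|^2+1)^2\to0$. For any $n_0$, the closed real span of these functions with $n\ge n_0$ contains every $t^j$. This follows by induction on $j$ from
\[
(-\tau_n)^{-j}\Bigl(\frac1{1+\tau_nt}-\sum_{i<j}(-\tau_nt)^i\Bigr)=\frac{t^j}{1+\tau_nt}\longrightarrow t^j .
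\]
Treat the terms one after another, using larger $n_0$ each time. We approximate $R^\sharp$ by a finite sum of terms $\rho\,b/(|K|^4+(k\cdot V)^2)$ with distinct $k$. Now $b$ is a non-zero multiple of a coordinate vector, so $k\cdot b\ne0$. For each term take
\[
K_3=-\operatorname{sign}(k\cdot b),\qquad a_K=\sqrt{2\rho}\,\bigl(|k\cdot b|^{-1/2}b,\ |k\cdot b|^{1/2}\bigr).
\]
Then $a_K\cdot K=0$ and $\frac12(a_K)_3(a_K)_h=\rho b$. Finally, truncate the Fourier series of $\sqrt{2\rho}$.
\end{proof}

\subsection{The end of the proof of Theorem \ref{thm:real}}

First let $n=4$. We may assume that $X$ is polynomial in $(\xi,p)$. Lemma \ref{lem:span} gives $U$ and a polynomial $N(z,v,p)$ in $(v,p)$ with
\begin{equation}\label{eq:N}
\Xi_0\bigl(\partial_z[N(z,v_\xi,p)]\bigr)=X_p(\xi).
\end{equation}
Fix a smooth compactly supported function $\chi(\xi,p)$ equal to $1$ near $B\times P$. Choose $R_0$ and a cube $P'$ such that, on $\operatorname{supp}\chi$, we have $\|v_\xi\|_{1/2}+1\le R_0$ and $p\in P'$. We shall choose, in this order,
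\[
\kappa,\quad c,\quad\text{the wave system},\quad\eta,\quad M,\quad L,
\]
where $\kappa,c,\eta$ are small and $M,L$ are large.

\emph{Step 1: the equations.} Let $\mathbf P$ be the Leray projection followed by removal of the horizontal average. Put
\[
\mathcal B(u,w)=\mathbf P\operatorname{div}(u\otimes w+w\otimes u).
\]
The operators $\mathbf P$ and $|\nabla|^{-1}\mathcal B$ are bounded in the Wiener norm, uniformly in $L$. Take the force
\[
F_p=\sqrt\eps\,f,\qquad f=\mathbf P\operatorname{Re}\sum_Ka_K(z,p)e^{iK\cdot x}.
\]
It is a trigonometric polynomial on $\T_L$, because $L$ is an integer. Write $u=V+\sqrt\eps\,W$ with $V\in\mathcal V$ and $W\in\mathcal W$, and measure time in units of $L^2$. Then \eqref{eq:NS} is equivalent to
\begin{align}
V_t&=V_{zz}-\partial_z\langle W_3W_h\rangle,\label{eq:V}\\
\eps^2W_t&=\Delta W+f-\mathcal B(V,W)-\tfrac12\sqrt\eps\,\mathcal B(W,W).\label{eq:W}
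\end{align}

Let $\widetilde V$ be the part of $V$ with frequencies $|n|\le M$. Put $\sigma=c/(20R_0)$, and define new variables $(v,q)\in\mathcal V\times\mathcal W$ by
\[
V=ce+\sigma v,\qquad W=W_*+\eta q,\qquad W_*=\mathbf PZ(\widetilde V).
\]
This is a smooth change of coordinates on an open subset of $\mathcal X$. The flux we want is
\[
R^\sharp(V)=ce'-\sigma\bigl(Av+\kappa N(z,v,p)\bigr).
\]
Equations \eqref{eq:V} and \eqref{eq:W} become
\begin{equation}\label{eq:vq}
v_t=\cL v+\partial_z(\kappa N+g_1),\qquad\eps^2q_t=\Delta q+|\nabla|g_2,
\end{equation}
where
\begin{align*}
\sigma g_1&=R^\sharp(V)-\langle W_3W_h\rangle,\\
|\nabla|g_2&=-\mathcal B(V,q)+\eta^{-1}\Bigl\{\mathrm{Res}-\mathcal B(V-\widetilde V,W_*)-\tfrac12\sqrt\eps\,\mathcal B(W,W)-\eps^2\partial_tW_*\Bigr\},\\
\mathrm{Res}&=\Delta W_*+f-\mathcal B(\widetilde V,W_*).
\end{align*}
The term $\partial_tW_*$ is expressed through \eqref{eq:V}, so that $g_1$ and $g_2$ are functions of $(v,q,p)$.

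\emph{Step 2: the errors are small.} We estimate $g_1\in\A$ and $g_2\in\mathcal W$ in the $C^{r+1}$ norm on $\{\|v\|_{1/2}\le R_0,\ \|q\|\le1,\ p\in P'\}$. The bounds below hold on the complex ball of twice this size in $(v,q)$, and also for the derivatives in $p$. So the Cauchy estimates give them in $C^{r+1}$. The constants in $O(\cdot)$ do not depend on $\eta,M,L$, while those in $O_M(\cdot)$ may depend on $M$.

We have $\|W_*\|=O(1)$ and $\|V-\widetilde V\|\le M^{-1/2}\|V\|_{1/2}$. The envelopes $b_K=a_K/(|K|^2+ik\cdot\widetilde V)$ are orthogonal to $K$, and each of their $z$-derivatives is $O_M(1)$. The frequencies of $b_Ke^{iK\cdot x}$ are $K+(0,0,\eps n)$, and the symbol of $\mathbf P$ is Lipschitz on the frequencies of $\mathcal W$. Therefore, with $Z=Z(\widetilde V)$,
\[
W_*=Z+O_M(\eps).
\]
An $x_3$-derivative that falls on $b_K$ or on $\widetilde V$ produces a factor $\eps$. Using $b_K\cdot K=0$ again, we get
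\[
\Delta Z-\operatorname{div}(\widetilde V\otimes Z+Z\otimes\widetilde V)
=-\operatorname{Re}\sum_K(|K|^2+ik\cdot\widetilde V)\,b_Ke^{iK\cdot x}+O_M(\eps).
\]
Applying $\mathbf P$ and adding $f$ gives $|\nabla|^{-1}\mathrm{Res}=O_M(\eps)$. Also $\partial_t\widetilde V=O_M(1)$ by \eqref{eq:V}, so $\partial_tW_*=O_M(1)$. Finally $\langle Z_3Z_h\rangle=R(\widetilde V)=R(V)+O(M^{-1/2})$. Altogether
\begin{align*}
g_1&=\sigma^{-1}(R^\sharp-R)(V)+O(\eta)+O(M^{-1/2})+O_M(\eps),\\
g_2&=-|\nabla|^{-1}\mathcal B(V,q)+\eta^{-1}\bigl(O(M^{-1/2})+O_M(\sqrt\eps)\bigr).
\end{align*}
The first term of $g_2$ is at most a constant times $c$, and this constant does not depend on the wave system. So, given $\kappa$, we choose $c$ small, then a wave system by Lemma \ref{lem:stress}, then $\eta$, then $M$. For all large $L$ we obtain
\begin{equation}\label{eq:small}
\|g_1\|_{C^{r+1}}+\|g_2\|_{C^{r+1}}<\kappa^2 .
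\end{equation}

\emph{Step 3: reduction.} The operator $e^{t\partial_z^2}\partial_z:\A\to\mathcal V$ has norm $O(t^{-3/4})$. By Duhamel's formula, $e^{t\cL}$ is a strongly continuous semigroup on $\mathcal V$, compact for $t>0$, and $e^{t\cL}\partial_z$ obeys the same bound for $t\le1$. By Lemma \ref{lem:spec}, $e^{t\cL}$ decays exponentially on $\ker\Pi$. On $\mathcal W$ we have
\[
\|e^{t\Delta/\eps^2}\|\le e^{-t},\qquad
\int_0^\infty\bigl\|\eps^{-2}|\nabla|e^{t\Delta/\eps^2}\bigr\|\,dt\le\int_0^\infty\sup_{\zeta\ge1}\zeta e^{-s\zeta^2}\,ds<\infty .
\]

Write $v=v_\xi+v^s$ with $v^s\in\ker\Pi$. Multiply $\kappa N+g_1$ and $g_2$ in \eqref{eq:vq} by $\chi(\xi,p)$, and add the equation $\dot p=0$. We get a system as in Lemma \ref{lem:cm}, with center variables $(\xi,p)$, with $y=(v^s,q)$, and with
\[
E(t)=\bigl(e^{t\cL},\ e^{t\Delta/\eps^2}\bigr),\qquad
\Gamma(t)=\bigl(e^{t\cL}(1-\Pi)\partial_z,\ \eps^{-2}|\nabla|e^{t\Delta/\eps^2}\bigr).
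\]
The constants $C_0,\beta_0$ depend only on $U$. By \eqref{eq:small}, the nonlinearity has $C^{r+1}$ norm at most $C\kappa$, where $C$ depends only on $U,N,\chi,r$. For small $\kappa$ we obtain an invariant graph whose $C^r$ norm is at most $C'\kappa$, with $C'$ of the same kind. By \eqref{eq:N} and \eqref{eq:small}, the motion on this graph over $B\times P$ is
\[
\dot\xi=\kappa Y_p(\xi),\qquad\|Y-X\|_{C^r(B\times P)}\le C''\kappa .
\]
We fix $\kappa$ with $C''\kappa<\delta$.

Let $\iota$ parametrize the graph at the parameter $p$, in the original variable $u$. Put $\Xi(u)=\Xi_0((\langle u\rangle-ce)/\sigma)$ and $\tau=\kappa\eps^2$. Solutions of the modified system solve \eqref{eq:NS} while $\xi\in B$, and this gives (R1). If $u(0)$ is close enough to a point of $\iota(\mathcal O)$, the solution on the graph provided by Lemma \ref{lem:cm} starts over $\mathcal O$. The two solutions stay so close that $\xi$ never leaves $B$, and this gives (R2). A small change of the force adds small constants to $g_1$ and $g_2$. So \eqref{eq:small} persists, which proves the last assertion of the theorem.

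Finally let $n<4$. Apply the case $n=4$ to the family $(\kappa'X_p(\xi),-\xi')$ on $\R^n\times\R^{4-n}$, on a larger ball and cube, with $r+1$ in place of $r$ and with error $\kappa'^2$. After a cutoff, Lemma \ref{lem:cm} applies to the realized family with $\mathcal Y=\R^{4-n}$, provided $\kappa'$ is small. It gives an attracting graph over $B\times P$ carrying the field $\kappa'(X_p+O(\kappa'))$, where the error is measured in $C^r$. Composing the two graphs and the two tracking estimates completes the proof.\qed

\section{Proof of Theorem \ref{thm:code}}\label{s:code}

Let $f$ be the family of return maps of $Y$. It is $C^4$-close to the model, jointly in $(x,y,p)$. In this section ``small'' means as small as we wish when $Y$ is close enough to $X$. The constants $C$ do not depend on the words or on $m$.

\subsection{Straightening the stable leaves}

Let $\psi(x)$ be a smooth function equal to $1$ on $\pm[\gamma/3,7/4]$ and supported in $\pm(\gamma/4,2)$. Write $f=(f_1,f_2)$. On slope fields $s(x,y,p)$ over $\R\times J\times P$, consider the operator
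\[
\mathcal Ts=\psi\,\frac{\partial_yf_2\cdot s\circ f-\partial_yf_1}{\partial_xf_1-\partial_xf_2\cdot s\circ f}.
\]
For the model it is $s\mapsto\psi\,(\theta/\lambda)\,s\circ f$. Use the norm $\sum_{k\le3}\varrho^k\sup|D^ks|$, with $\varrho$ tiny compared with the derivatives of $\psi$. Since $\theta\lambda^2<1/100$, the operator $\mathcal T$ preserves a small ball for this norm and contracts the $C^0$ distance there. So it has a fixed point $s$ that is small in $C^2$.

Where $\psi=1$, the map $f$ preserves the integral curves of $dx/dy=s$. Replace $x$ by the abscissa at which the integral curve through $(x,y)$ meets $y=0$. Let $I=[-1-\gamma,1+\gamma]$. In the new coordinates $f$ is $C^2$-close to the model, and its outer branches have the form
\[
(e_\pm(x,p),\ k_\pm(x,y,p))\qquad\text{over }e_\pm^{-1}(I)\subset I,
\]
with $2\le\partial_xe_\pm\le3$ and $|\partial_yk_\pm|\le2\theta$.

\subsection{Critical points and critical values}

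For a finite word $c$, let $e_c$ be the composition of the maps $e_\pm$ along $c$. The image of the line $y=0$ under the corresponding branches is a graph $y=y_c(x,p)$ over $I$. These graphs satisfy
\[
y_{c\pm}=k_\pm\bigl(e_\pm^{-1},\ y_c\circ e_\pm^{-1}\bigr).
\]
By induction on this contracting recursion, the first and second derivatives of $y_c$ in $(x,p)$ are small, uniformly in $c$. Hence $x\mapsto f_1(x,y_c(x,p),p)$ is strictly convex on $G_i$, with second derivative close to $2$. Let $x_i(c,p)$ be its minimum point and $b_i(c,p)$ its minimum value. Put
\[
a_i(c,p)=e_c^{-1}(x_i(c,p)).
\]
Passing to the limit, we define $b_i(c^-,p)$ for left-infinite words $c^-$, and $a(c^+,p)$ for right-infinite words $c^+$. The latter is the abscissa of the stable leaf with itinerary $c^+$. These functions have three properties.
\begin{itemize}
\item[(P1)] The functions $b_i-p_i$, $a_i$ and $a$ have Lipschitz constant at most $1/4$ in $p$, for the maximum norm.
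\item[(P2)] If two words share their last $k$ letters, their values of $b_i$ differ by at most $C2^{-k}$. If they share their first $k$ letters, the same holds for their values of $a_i$ or $a$.
\item[(P3)] For all $i$ and all $p\in P$, there are $c^-$ and $c^+$ with $b_i(c^-,p)=a(c^+,p)$.
\end{itemize}
Properties (P1) and (P2) follow from the bounds on $y_c$ and the contraction of $e_\pm^{-1}$ and $k_\pm$. For (P3), look at the line of tangencies $x=g_i$ of the model. The unstable lamination cuts it in a Cantor set with hull $[-1,1]$ and thickness $\theta/(1-2\theta)$. The stable lamination cuts it in a Cantor set with hull $[-2-p_i,-p_i]$ and thickness $1/(\lambda-2)$. The product of the thicknesses exceeds $10$. So Lemma \ref{lem:newhouse} applies, uniformly on the compact set $P$.

\subsection{Choice of the parameter}

Let $w_0$ be any word of length $m_0$, and read the subscripts of $a_j,b_j,x_j$ modulo $12$. We construct words $c_j$ of length $3m_j$, right-infinite words $c_j^+$ and parameters $p^j$. Put
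\[
\Delta_j=b_j(c_j,\cdot)-a_{j+1}(c_{j+1},\cdot),\qquad\Delta_j^*=b_j(c_j,\cdot)-a(c^+_{j+1},\cdot).
\]
We shall arrange that
\begin{equation}\label{eq:ind}
\Delta_j^*(p^j)=0,\qquad\Delta_k(p^j)=0\quad\text{for }\max(0,j-11)\le k<j .
\end{equation}

Start with $p^{-1}=0$ and any $c_0^+$. Given $p^{j-1}$ and $c_j^+$, use (P3) to find $c_j^-$ and $c_{j+1}^+$ with $b_j(c_j^-,p^{j-1})=a(c_{j+1}^+,p^{j-1})$. Let $c_j$ consist of the first $m_j$ letters of $c_j^+$, then $w_j$, then the last $m_j$ letters of $c_j^-$.

By (P2) and the previous step, every function in \eqref{eq:ind} has modulus at most $C2^{-m_j}$ at $p^{j-1}$. There are at most twelve such functions. By (P1), each is a different coordinate of $p$ plus a $\frac12$-Lipschitz function. The contraction principle gives a common zero $p^j$ with
\[
|p^j-p^{j-1}|\le C2^{-m_j}.
\]
For large $m$ the $p^j$ stay near $0$ and converge to some $p\in P$. Since $\Delta_j(p^{j+11})=0$, we have $|\Delta_j(p)|\le C2^{-m_{j+12}}$. Now $(4/3)^{11}>23$ and $3^{12}<2^{20}$, so
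\begin{equation}\label{eq:link}
|\Delta_j(p)|\le\rho_j^2,\qquad\text{where }\rho_j=3^{-6m_{j+1}} .
\end{equation}

\subsection{The end of the proof of Theorem \ref{thm:code}}

At this parameter, consider the boxes
\[
B_j=\bigl\{|x-x_j(c_j)|\le\rho_j,\ |y-y_{c_j}(x)|\le\rho_j^2\bigr\}\subset D_0 .
\]
They are centered at critical points. So by \eqref{eq:link}, each point of $f(B_j)$ has abscissa within $C\rho_j^2$ of $a_{j+1}(c_{j+1})$, and ordinate in $[-1,1]$. For large $m$,
\[
3^{3m_{j+1}}\,C\rho_j^2=C\,3^{-9m_{j+1}}\le\rho_{j+1},\qquad(2\theta)^{3m_{j+1}}\le\rho_{j+1}^2 .
\]
The second inequality holds because $500^3>3^{16}$. By the first, such a point follows the word $c_{j+1}$ and arrives with abscissa within $\rho_{j+1}$ of $x_{j+1}(c_{j+1})$. By the second, it arrives within vertical distance $\rho_{j+1}^2$ of the graph of $y_{c_{j+1}}$. Hence
\[
f^{1+3m_{j+1}}(B_j)\subset B_{j+1}.
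\]
A short flow box ending at the interior of $B_0$ is therefore coded by $(w_j)$.\qed

\section{Proof of Theorem \ref{thm:adapted}}\label{s:adapted}

List the periodic sequences of signs so that each occurs infinitely often. Let $w_j$ be the first $m_j$ letters of the $j$-th sequence in the list. Let $\mathcal M$ be the set of invariant probability measures of $Y_p$ on the suspended horseshoe.

\subsection{Recovering all invariant measures}

Let $\mu_T$ be the empirical measure of $\xi$ up to time $T$. Let $[T_j,T_j']$ be the time interval in which $\xi$ reads $w_j$, and let $\nu_j$ be its empirical measure over this interval. Then
\[
\mu_{T_j'}=(1-t_j)\mu_{T_j}+t_j\nu_j,\qquad t_j=1-T_j/T_j' .
\]
Return times lie between two positive constants, and $\sum_{i\le j}m_i\le Cm_j$. So $t_j\ge t_*$ for a constant $t_*>0$.

A point whose itinerary agrees with that of a periodic point for $k$ steps in both directions lies within $C2^{-k}$ of it. So the measure on every closed orbit of the horseshoe is an accumulation point of $(\nu_j)$. These measures are dense in $\mathcal M$ \cite{Si}, so every $\nu\in\mathcal M$ is an accumulation point of $(\nu_j)$. Passing to a further subsequence gives
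\begin{equation}\label{eq:rep}
\nu=\mu+t^{-1}(\mu'-\mu)\qquad\text{for some }\mu,\mu'\in\mathcal A(\xi),\ t\in[t_*,1].
\end{equation}

Suppose that $\frac1T\int_0^T\xi$ converges. Then all measures in $\mathcal A(\xi)$ have the same barycenter, and by \eqref{eq:rep} so do all measures in $\mathcal M$. This is false for the continuations of the two closed orbits singled out in Subsection \ref{ss:model}.

\subsection{Counting}

By Kantorovich--Rubinstein duality, $W_1$ is induced by a norm on signed measures of total mass zero. The right side of \eqref{eq:rep} is therefore Lipschitz in $(\mu,\mu',t)$, and
\begin{equation}\label{eq:cover}
\mathcal N(C\delta,\mathcal M)\le\delta^{-1}\,\mathcal N(\delta,\mathcal A(\xi))^2\qquad(0<\delta<1).
\end{equation}

To bound the left side from below, we use an argument of Berger and Bochi \cite{BBo}. The horseshoe has $N\ge2^n/n$ closed orbits whose number of returns divides $n$. They are at mutual distance at least $C^{-n}$, because the return map is Lipschitz and their itineraries differ within $n$ steps. By the Gilbert--Varshamov bound, for large $n$ there are at least $e^{N/C}$ sets $S$, each made of $\lfloor N/2\rfloor$ of these orbits, with $\#(S\setminus S')\ge N/10$ whenever $S\ne S'$. Associate with $S$ the average of the measures on its orbits. Testing against the distance to the union of the orbits in $S'$ shows that two such averages are at least $C^{-n}/5$ apart.

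Hence $\mathcal N(\delta,\mathcal M)\ge\exp(\delta^{-2\alpha})$ for some $\alpha>0$ and all small $\delta$. Together with \eqref{eq:cover}, this completes the proof of Theorem \ref{thm:adapted}.\qed

\end{document}
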